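\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\def \remark {\noindent {\bf Remark.}\ \ }
\def \R {\mathbb{R}}
\def \Z {\mathbb{Z}}
\def \E {\mathbb{E}}
\def \one {{\bf 1}}
\def \e {\varepsilon}
\def \d {\delta}
\def \s {\sigma}
\def \conv {{\rm conv}}

\begin{document}
\title{A counterexample to the Covering Conjecture \\
       and a sharp formula for the uniform entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle two questions on how well the combinatorial (fat-shattering)
dimension controls metric entropy. 1. The Covering Conjecture of Rudelson
and Vershynin is false, even for symmetric convex bodies, and so is the
real valued Sauer--Shelah lemma that they conjectured. For every fixed ratio
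of scales there is an $\e>0$ such that the $L_\infty$ entropy of a class of
dimension $v$ on $n$ points can exceed $v\log^{1+\e}n$.
2. The uniform $L_2$ entropy of any class is bounded by the integral of its
dimension against $ds/s$, and for convex classes the two are equivalent.
This implies the main entropy theorems of Rudelson and Vershynin and is
optimal for every dimension profile.
\end{abstract}

\section{Introduction}

The size of a class of $\{0,1\}$-valued functions is governed by its
Vapnik--Chervonenkis dimension. This paper is about how much of that
principle survives for real valued functions. We give a sharp positive
answer for the $L_2$ entropy, and we disprove the answer that was
conjectured for the $L_\infty$ entropy.

Let $F$ be a class of real functions on a set $\Omega$, and let $t>0$.
A set $\s\subseteq\Omega$ is {\em $t$-shattered} by $F$ if there is
$\lambda:\s\to\R$ with the following property: for each $S\subseteq\s$,
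some $f\in F$ satisfies $f\le\lambda$ on $S$ and $f\ge\lambda+t$ on
$\s\setminus S$. The {\em combinatorial dimension} $v(F,t)$ is the supremum
of the sizes of the $t$-shattered sets. The {\em uniform entropy} $D(F,t)$
is the supremum of $\log|A|$ over all finitely supported probability
measures $\mu$ and all sets $A\subseteq F$ that are $t$-separated in
$L_2(\mu)$. Separation in the supremum norm defines $D_\infty(F,t)$.
Logarithms are natural, and $C,c,C_1,\ldots$ are positive absolute constants.

Following the work of Talagrand \cite{T}, Mendelson and Vershynin \cite{MV}
proved that $D(F,t)\le C\,v(F,ct)\log(2/t)$ for $0<t<1$ and classes bounded
by $1$. Rudelson and Vershynin \cite{RV} removed the logarithm in two ways.
Their central theorem states that for every class
\begin{equation}\label{rv integral}
  \int_0^\infty\sqrt{D(F,t)}\,dt\le C\int_0^\infty\sqrt{v(F,t)}\,dt .
\end{equation}
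They also showed that $D(F,t)\le C_a\,v(F,ct)$ whenever
$v(F,as)\le\frac12v(F,s)$ for some $a>1$ and all $s$. Both results come from
the estimate (\cite{RV}, Lemma 6.2)
\begin{equation}\label{rv sum}
  D(F,t)\le C\log a\sum_{j\ge0}4^j\,v(F,ca^jt),\qquad a>2 .
\end{equation}
Our first theorem removes the weights $4^j$ and shows that nothing more
can be gained.

\begin{theorem}\label{formula}
For every class $F$ and every $t>0$,
\begin{equation}\label{upper}
  D(F,t)\le C\int_{ct}^\infty v(F,s)\,\frac{ds}{s}.
\end{equation}
If $F$ is convex, then also
\begin{equation}\label{lower}
  D(F,t)\ge c\int_{Ct}^\infty v(F,s)\,\frac{ds}{s}.
\end{equation}
\end{theorem}

All the bounds quoted above follow from \eqref{upper}. The converse is not
true: if $v(F,s)\le d\log^{-2}(e+s)$, then \eqref{upper} gives
$D(F,1)\le Cd$, which no choice of $a$ in \eqref{rv sum} does.
Apart from its values at jumps, every profile $s\mapsto v(F,s)$ is the
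profile of a product of intervals. So by \eqref{lower}, the bound
\eqref{upper} is the best possible one in terms of the profile.

The $L_\infty$ entropy is the harder case. Let $|\Omega|=n$, let $F$ be
bounded by $1$, and let $0<t<1/2$. Alon, Ben-David, Cesa-Bianchi and Haussler
\cite{ABCH} bounded $D_\infty(F,t)$ by a multiple of $\log^2n$. Rudelson and
Vershynin proved that for $0<\e<1$,
\begin{equation}\label{rv infty}
  D_\infty(F,t)\le C\,v\log(n/vt)\,\log^\e(2n/v),\qquad v=v(F,c\e t),
\end{equation}
and conjectured that the last factor is unnecessary:
\begin{equation}\label{conj infty}
  D_\infty(F,t)\le C\,v\log(n/vt),\qquad v=v(F,ct).
\end{equation}
This would be the exact analogue of the Sauer--Shelah lemma.
Aiyer, Mansour, Moran, Shao and Waknine \cite{AMMSW} recently obtained
the bound $O(\log n)$ for a fixed class, with a constant that depends on the
dimension. They also gave examples with entropy $\log^{2-o(1)}n$, but only
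for covering radii below the shattering scale. Such examples do not bear on
\eqref{conj infty}, where $c$ may be arbitrarily small. See \cite{AHMW} for
a recent comparison of the known bounds. We prove that \eqref{conj infty}
fails by a power of $\log n$, whatever the constants.

\begin{theorem}\label{infty}
Let $1\le s\le c\log\log\log n$ and $\e=e^{-Cs}$. There is a class $F$ of
$[0,1]$-valued functions on $n$ points such that $v=v(F,1/s)\ge1$ and
$$
  D_\infty(F,1)\ge v\,\log^{1+\e}n .
$$
\end{theorem}

For fixed $s$ and large $n$, the class $\frac14F$ violates
\eqref{conj infty} at $t=1/4$. Thus \eqref{rv infty} has the right form.
At a fixed ratio of scales the optimal exponent of the logarithm is strictly
larger than $1$, and it tends to $1$ as the ratio grows.

Behind \eqref{conj infty} stands a geometric conjecture. For a convex body
$K\subset\R^n$, let $N(K,Q)$ be the least number of translates of
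$Q=[0,1]^n$ that cover $K$. The {\em cell content} $\Sigma(K)$ counts the
pairs $(\s,w)$, with $\s\subseteq\{1,\ldots,n\}$ and $w\in\Z^\s$, for which
$w+[0,1]^\s$ lies in the coordinate projection $P_\s K$. The empty set $\s$
contributes $1$. The {\em Covering Conjecture} (\cite{RV}, Conjecture 2.1)
asserts that
$$
  N(K,Q)\le\Sigma(CK)^C .
$$
The main covering theorem of \cite{RV} proves this with $Q$ replaced by a
larger body, the {\em tower}, which lies in a cube of side $C\log\log n$.
For $Q$ itself, \cite{RV} gives $N(K,Q)\le\Sigma(C\e^{-1}K)^M$ with
$M\le C\log^\e n$. Our main result shows that an exponent of this kind
is unavoidable.

\begin{theorem}\label{cubes}
Let $1\le s\le c\log\log\log n$ and $\e=e^{-Cs}$. There is a symmetric convex
body $K\subset\R^n$ such that $\Sigma(sK)\ge2$ and
$$
  N(K,Q)\ge\Sigma(sK)^M,\qquad M=\log^\e n .
$$
In particular, the Covering Conjecture is false.
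\end{theorem}

By rescaling, the tower cannot be replaced by any body contained in a cube
of side $o(\log\log\log n)$. We do not determine the optimal $\e$ as a
function of $s$. It lies between $e^{-Cs}$ and $C/s$.

Section \ref{s:method} describes the ideas and their sources. The
counterexample is built in Section \ref{s:class}, and Theorems \ref{infty}
and \ref{cubes} are deduced from it in Section \ref{s:cubes}.
Section \ref{s:entropy}, which is independent of the others, contains the
proof of Theorem \ref{formula}.

\section{The Method}\label{s:method}

This section is informal. Our functions are indexed by the words $x$ of a
binary code of length $m$ and constant rate. The points of the domain are
{\em tests}. A test reads $x$ in a {\em window} of about $m/L$ positions
and compares it with a pattern. There are about $n=e^{Cm/L}$ tests, so the
entropy is of order $L\log n$. We need the dimension to be at most about
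$d=L/a$, with $a$ large.

If a test only checked exact agreement, about $L$ tests would be shattered.
So we let it grade partial agreement. Suppose that two words agree in $d$
windows. These cover about a $1/a$ fraction of a further window. If the
test in that window accepts so much agreement at its next grade, then its
outcome is tied to the others, and shattering is prevented. The accepted
fraction is raised to a fixed power from one grade to the next. This is
why $\e$ is exponentially small in $s$.

A test that accepts every partial agreement cannot separate two words that
agree in many positions. We therefore allow it to disregard a prescribed set
of positions. The difficulty is that in a large family of tests, each one
might disregard the windows of all the others. We exclude this with a
tournament on the windows: a test may only disregard positions described by
windows that its own window beats. Finally, the sets of agreement are
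described by {\em monotone} formulas, which forces them to meet the other
windows in the expected proportion.

The starting point for this construction was OpenAI's counterexample to the
duality of metric entropy \cite{O}. From it we take the idea of viewing a
large set through many small labels, of measuring a bounded number of
propagation steps on a logarithmic scale, and of discarding a bad set that
depends on the pair to be separated. The domain in \cite{O} is larger than
the separated set, so that example does not contradict either conjecture
above. The tournament, the monotone formulas and the bound on the dimension
are the new ingredients.

Theorem \ref{formula} uses an iteration over scales, as does \eqref{rv sum}.
Rudelson and Vershynin double the exponent of the $L_p$ norm at each step,
and this produces the weights $4^j$. We keep the exponent fixed, truncate,
and square the scale at each step.

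\section{A separated class of small dimension}\label{s:class}

Both negative results rest on the following theorem.

\begin{theorem}\label{class}
Let $h\ge2$ and $a\ge2^{14}$ be integers, and put $d=a^{32^{h-1}}$ and $L=ad$.
Suppose that $\log n\ge6L^{2h+3}$. Then there is a class $F$ of
$\{0,1,\ldots,h\}$-valued functions on $n$ points such that
$\|f-g\|_\infty=h$ for all distinct $f,g\in F$, and
$$
  v(F,2)\le hd,\qquad \log|F|\ge\tfrac1{20}\,ad\log n .
$$
\end{theorem}

The proof takes up the rest of this section. We set
$$
  p=1/L,\quad R=L^{h+1},\quad u=4^R,\quad
  m=\lfloor\tfrac12L\log n\rfloor,\quad
  \d_k=a^{-32^{k-1}}\ \ (1\le k\le h).
$$
Note that $m\ge3R^2L^2$, $\d_{k+1}=\d_k^{32}$ and $\d_h=1/d$.

\paragraph{Monotone formulas}
A {\em formula} is an expression built from Boolean variables
$z_1,\ldots,z_u$ and the constants $0,1$ by the binary operations $\wedge$
and $\vee$. Its {\em size} is the number of occurrences of variables and
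constants. Writing formulas in prefix notation, we see that at most
$(u+5)^{2R}\le e^{4R^2}$ of them have size at most $R$.

We use the same letter for a formula and for the set of $z\in\{0,1\}^u$ that
satisfy it. Let $\nu$ be the product measure on $\{0,1\}^u$ with
$\nu\{z_i=1\}=p$. If $z_i$ does not occur in $\psi$, then changing $z_i$ from
$0$ to $1$ does not take a point out of $\phi\setminus\psi$. Hence
\begin{equation}\label{monotone}
  \nu\big((\phi\setminus\psi)\cap\{z_i=1\}\big)\ge p\,\nu(\phi\setminus\psi)
  \qquad\text{if $z_i$ does not occur in $\psi$.}
\end{equation}

\paragraph{The tournament, the windows and the code}
Fix a tournament on $\{1,\ldots,u\}$ in which, for every set of at most $R$
vertices, some vertex outside the set beats all its members. As Erd\H{o}s
\cite{E} observed, a random tournament will do. It fails with probability
at most $\binom uR(1-2^{-R})^{u-R}\le\exp(2R^2-2^{R-1})<1$.

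Next choose $z^1,\ldots,z^m\in\{0,1\}^u$, and write
$[\phi]=\{r\le m: z^r\in\phi\}$. We require that
\begin{equation}\label{sample}
  \Big|\frac{|[\phi]|}{m}-\nu(\phi)\Big|\le p
  \qquad\text{for all $\phi$ of size at most $R$.}
\end{equation}
By Hoeffding's inequality, independent points with law $\nu$ violate
\eqref{sample} with probability at most $2e^{4R^2-2mp^2}<1$.
The {\em windows} are the sets $E_i=[z_i]$. By \eqref{sample},
$|E_i|\le2pm\le\log n$.

Finally, let $X\subseteq\{0,1\}^m$ be a maximal set of words any two of which
differ in more than $m/4$ positions. The Hamming balls of radius $m/4$
around $X$ cover $\{0,1\}^m$, and each contains at most $e^{-m/8}2^m$ words.
Therefore
\begin{equation}\label{code}
  \log|X|\ge m/8\ge\tfrac1{20}L\log n .
\end{equation}

\paragraph{Tests}
A {\em test} is a triple $\tau=(i,\psi,y)$, where $1\le i\le u$,
$y\in\{0,1\}^{E_i}$, and $\psi$ is a formula of size at most $R$ such that
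$i$ beats the index of every variable occurring in $\psi$. Since
$6R^2\le L^{-1}\log n$, the number of tests is at most
$$
  4^Re^{4R^2}2^{\log n}\le e^{6R^2}n^{0.7}\le n .
$$

\begin{definition}
Let $1\le k\le h$. A word $x\in X$ {\em passes} the test $(i,\psi,y)$
{\em at level $k$} if there is a formula $\phi$ of size at most $L^{k-1}$,
called a {\em witness}, such that
$$
  x=y\ \text{ on }\ E_i\cap[\phi]
  \qquad\text{and}\qquad
  \nu(\phi\setminus\psi)\ge\d_k .
$$
Otherwise $x$ {\em fails} the test at level $k$.
\end{definition}

A witness at one level is a witness at all higher levels. Let $f_x(\tau)$ be
the number of levels at which $x$ fails $\tau$. Thus $x$ passes $\tau$ at
level $k$ if and only if $f_x(\tau)\le k-1$. Our class is
$F=\{f_x:x\in X\}$. To make the domain have exactly $n$ points, we add
points at which all the functions vanish.

\paragraph{Separation}
The next lemma and \eqref{code} give the separation and the cardinality
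claimed in Theorem \ref{class}.

\begin{lemma}\label{separation}
For distinct $x,x'\in X$ there is a test $\tau$ with $f_x(\tau)=0$ and
$f_{x'}(\tau)=h$.
\end{lemma}

\begin{proof}
We build a formula $\psi$ such that $x=x'$ on $[\psi]$, starting from
$\psi=0$. Suppose that there are a variable $z_i$ not occurring in $\psi$ and
a formula $\phi$ of size at most $L^{h-1}$ such that
\begin{equation}\label{step}
  x=x'\ \text{ on }\ E_i\cap[\phi]
  \qquad\text{and}\qquad\nu(\phi\setminus\psi)\ge1/d .
\end{equation}
Then we replace $\psi$ by $\psi\vee(z_i\wedge\phi)$ and repeat. Each step
preserves the agreement on $[\psi]$. By \eqref{monotone}, it increases
$\nu(\psi)$ by at least $p/d$. So the process stops after at most $Ld$ steps,
and the final formula has size at most $1+Ld(L^{h-1}+1)\le R$.

Choose $i$ that beats the indices of all variables in $\psi$, and let
$\tau=(i,\psi,x|_{E_i})$. The words $x,x'$ agree in fewer than $3m/4$
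positions, so $\nu(\psi)\le3/4+p\le1-\d_1$ by \eqref{sample}. Hence the
constant formula $1$ is a witness for $x$ at level $1$. A witness for $x'$ at
level $h$ would satisfy \eqref{step}. This is impossible, because $z_i$ does
not occur in $\psi$ and the process has stopped.
\end{proof}

\paragraph{Overlapping witnesses}
To bound the dimension we need witnesses that belong to different words and
different tests, and yet overlap. In a tournament, $l\to j$ means that $l$
beats $j$.

\begin{lemma}\label{overlap}
Let $0<\d\le2^{-14}$, and let $J$ be a tournament on $q\ge\d^{-9}$ vertices.
Suppose that for each $S\subseteq J$ and each $l\in S$ we are given a set
$A_{S,l}\subseteq\{0,1\}^u$ with $\nu(A_{S,l})\ge\d$. Then there are
$S,T\subseteq J$ and $j\in T\setminus S$ such that
$$
  \sum_{l\in S\cap T,\ l\to j}\nu(A_{S,l}\cap A_{T,l}\cap A_{T,j})\ge\d^5q .
$$
\end{lemma}

\begin{proof}
Put $A_{S,l}=\emptyset$ for $l\notin S$. Let $S,T$ be independent uniformly
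random subsets of $J$. For the moment fix $z\in\{0,1\}^u$, and write
$$
  \xi_l(S)=\one_{\{z\in A_{S,l}\}},\qquad
  \pi_l=\E_S\,\xi_l(S),\qquad
  \bar\pi=\frac1q\sum_l\pi_l .
$$
Consider the following sum over all arcs of the tournament:
$$
  Y=\sum_{l\to j}\one_{\{j\notin S\}}\,\xi_l(S)\,\xi_l(T)\,\xi_j(T).
$$
The signs $\e_j=2\cdot\one_{\{j\notin S\}}-1$ are orthonormal. By the Bessel
and Cauchy--Schwarz inequalities, $\sum_j|\E_S\,\e_j\xi_l(S)|\le\sqrt q$ for
each $l$. Hence
$$
  \E_SY\ge\frac12\sum_{l\to j}\pi_l\,\xi_l(T)\,\xi_j(T)-\frac12q^{3/2}.
$$
Let $b_l=\pi_l\xi_l(T)\in[0,1]$. Each pair of vertices carries exactly one
arc, so the last sum is at least
$$
  \sum_{l\to j}b_lb_j\ge\frac12\Big(\sum_lb_l\Big)^2-\frac q2 .
$$
Moreover, $\E_T\sum_lb_l=\sum_l\pi_l^2\ge q\bar\pi^2$. Jensen's inequality
now gives
$$
  \E_{S,T}Y\ge\tfrac14q^2\bar\pi^4-q^{3/2}.
$$
Next we integrate over $z$. We have $\int\bar\pi\,d\nu\ge\d/2$ and
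$q^{-1/2}\le\d^{9/2}\le2^{-7}\d^4$. Therefore
$$
  \E_{S,T}\int Y\,d\nu\ge\frac{q^2\d^4}{64}-q^{3/2}
  \ge\frac{q^2\d^4}{128}\ge\d^5q^2 .
$$
Fix $S,T$ with $\int Y\,d\nu\ge\d^5q^2$, and then a vertex $j$ whose incoming
arcs contribute at least $\d^5q$. Since this contribution is positive,
$j\in T\setminus S$.
\end{proof}

\paragraph{The dimension}
We now show that adjacent levels do not shatter $d$ tests.

\begin{lemma}\label{no shattering}
Let $1\le k<h$, and let $\tau_l=(i_l,\psi_l,y_l)$, $1\le l\le d$, be tests.
There is no family of words $x_S\in X$, $S\subseteq\{1,\ldots,d\}$, such that
$x_S$ passes $\tau_l$ at level $k$ for all $l\in S$ and fails $\tau_l$ at
level $k+1$ for all $l\notin S$.
\end{lemma}

\begin{proof}
Suppose that such words exist, and put $\d=\d_k$. Then $\d\le1/a\le2^{-14}$
and $d\ge\d^{-32}$. By the pigeonhole principle there is a set
$J\subseteq\{1,\ldots,d\}$ of one of two kinds:
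\begin{enumerate}
\item[(i)] the indices $i_l$, $l\in J$, are all equal, and $|J|\ge\d^{-9}$;
\item[(ii)] the indices $i_l$, $l\in J$, are all distinct, and $|J|\ge\d^9d$.
\end{enumerate}
In both cases $q=|J|\ge\d^{-9}$. We make $J$ a tournament. In case (i) the
orientation is arbitrary. In case (ii) we let $l\to j$ when $i_l$ beats $i_j$.

For $l\in S\subseteq J$, let $\phi_{S,l}$ be a witness that $x_S$ passes
$\tau_l$ at level $k$. Apply Lemma \ref{overlap} to the sets
$A_{S,l}=\phi_{S,l}\setminus\psi_l$, and let $S,T,j$ be its output. Put
$$
  P=\{l\in S\cap T:l\to j\},\qquad
  \chi_l=\phi_{S,l}\wedge\phi_{T,l}\wedge\phi_{T,j}\quad(l\in P).
$$
Each $\chi_l$ has size at most $3L^{k-1}$, and
\begin{equation}\label{large overlap}
  \sum_{l\in P}\nu(\chi_l\setminus\psi_j)\ge\d^5q .
\end{equation}
The three witnesses in $\chi_l$ give three equalities:
\begin{equation}\label{chain}
  x_S=y_l=x_T=y_j\qquad\text{on }\ E_{i_l}\cap E_{i_j}\cap[\chi_l].
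\end{equation}
We claim that $x_S$ passes $\tau_j$ at level $k+1$. As $j\notin S$, this
will be a contradiction.

{\bf Case (i).} By \eqref{large overlap}, some $l\in P$ satisfies
$\nu(\chi_l\setminus\psi_j)\ge\d^5\ge\d_{k+1}$. Since $E_{i_l}=E_{i_j}$,
\eqref{chain} shows that $\chi_l$ is the required witness.

{\bf Case (ii).} Consider the formula
$$
  \Phi=\bigvee_{l\in P}(z_{i_l}\wedge\chi_l).
$$
Its size is at most $4dL^{k-1}\le L^k$, and $x_S=y_j$ on $E_{i_j}\cap[\Phi]$
by \eqref{chain}. It remains to bound $\nu(\Phi\setminus\psi_j)$ from below.

For $l\in P$ the vertex $i_l$ beats $i_j$. By the definition of a test,
$z_{i_l}$ then does not occur in $\psi_j$, so \eqref{monotone} applies.
Let $Z=\sum_{l\in P}z_{i_l}$. The indices are distinct and $pd=1/a$, so
$\int Z^2d\nu\le pd+p^2d^2\le1$. Using \eqref{large overlap},
\eqref{monotone} and the Cauchy--Schwarz inequality, we get
$$
  p\,\d^5q
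  \le\sum_{l\in P}\nu\big((\chi_l\setminus\psi_j)\cap\{z_{i_l}=1\}\big)
  \le\int_{\Phi\setminus\psi_j}Z\,d\nu
  \le\nu(\Phi\setminus\psi_j)^{1/2}.
$$
Finally, $pq\ge\d^9/a\ge\d^{10}$. Hence
$\nu(\Phi\setminus\psi_j)\ge\d^{30}\ge\d_{k+1}$, and $\Phi$ is a witness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Only the bound on $v(F,2)$ is left. Let $\s$ be $2$-shattered, with level
function $\lambda$. Every $\tau\in\s$ is a test, and
$0\le\lambda(\tau)\le h-2$. Put $k(\tau)=\lfloor\lambda(\tau)\rfloor+1$.
If $f_x(\tau)\le\lambda(\tau)$, then $x$ passes $\tau$ at level $k(\tau)$.
If $f_x(\tau)\ge\lambda(\tau)+2$, then $x$ fails $\tau$ at level $k(\tau)+1$.
By Lemma \ref{no shattering}, $k(\tau)$ takes each of the values
$1,\ldots,h-1$ fewer than $d$ times. So $|\s|\le hd$.
\end{proof}

\remark The dimension bound in Theorem \ref{class} does not grow with $n$.
For fixed $h$ we obtain classes of dimension at most $hd$ and entropy at least
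$\frac1{20}d^{1+\gamma}\log n$, where $\gamma=32^{1-h}$. Hence the constant in
the $O(\log n)$ bound of \cite{AMMSW} cannot be linear in the dimension, at
any fixed ratio of scales.

\section{Covering by Cubes}\label{s:cubes}

To pass from a class to a convex body, we use a standard comparison with
Rademacher averages.

\begin{lemma}\label{hull}
There is an absolute constant $b\ge2$ with the following property. Let
$h\ge2$, and let $F\subseteq[0,h]^n$ be a finite set with $v(F,2)\le v$,
where $v\ge1$. Then the body $B=\conv(F\cup-F)+[-1,1]^n$ satisfies
$v(B,b)\le Ch^3v$.
\end{lemma}

\begin{proof}
We have $v(F,s)=0$ for $s>h$. So by \eqref{upper} there is an absolute
constant $r\ge1$ such that $D(F,r)\le Cv\log h$. Let $b=4r+2$. A set $\s$ of
size $k\ge1$ that is $b$-shattered by $B$ is $4r$-shattered by
$\conv(F\cup-F)$. Hence, for independent random signs $\e_i$,
$$
  2rk\le\E\max_{f\in F}\Big|\sum_{i\in\s}\e_if(i)\Big| .
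$$
Take an $r$-net in $F$ of cardinality at most $e^{Cv\log h}$ for the $L_2$
norm of the uniform probability measure on $\s$. Replacing $f$ by the nearest
point of the net changes the sum by at most $rk$. By the subgaussian maximal
inequality, the right side is therefore at most $rk+Ch\sqrt{kv\log h}$.
It follows that $k\le Ch^2v\log h\le Ch^3v$.
\end{proof}

\paragraph{Choice of the parameters}
Let $1\le s\le c\log\log\log n$. With $b$ from Lemma \ref{hull}, set
$$
  h=\lceil2bs\rceil,\qquad\kappa=64^{-h},\qquad
  a=\lfloor\log^\kappa n\rfloor .
$$
Note that $\kappa/2\ge e^{-Cs}=\e$. If $c$ is small enough, then $n$ is large
and $\kappa\ge(\log\log n)^{-1/2}$. Thus
$\log^{\kappa/2}n\ge\exp(\frac12\sqrt{\log\log n})$, which exceeds any fixed
multiple of $h^4$. So for any prescribed absolute constant $C_1\ge2^{14}$ we
may assume that
\begin{equation}\label{a large}
  a\ge C_1h^4\log^\e n .
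\end{equation}
In the notation of Theorem \ref{class},
$$
  6L^{2h+3}\le a^{(2h+4)(32^{h-1}+1)}\le a^{64^h}\le\log n .
$$
That theorem therefore applies. Let $F$ be the class it provides. By
\eqref{a large},
\begin{equation}\label{F large}
  \log|F|\ge\frac{C_1}{20}\,h^4d\,\log^{1+\e}n .
\end{equation}

\begin{proof}[Proof of Theorem \ref{infty}]
The class $F'=h^{-1}F$ takes values in $[0,1]$ and is $1$-separated in the
supremum norm. Since $h\ge2s$, we have $1\le v(F',1/s)\le v(F,2)\le hd$.
Now apply \eqref{F large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubes}]
Let $B$ be the body of Lemma \ref{hull}, and put $K=(2/h)B$. The points of
$(2/h)F\subseteq K$ are at supremum distance $2$ from each other. Hence
$N(K,Q)\ge|F|$. Also, some one-dimensional coordinate projection of $sK$ has
length at least $2$, so $\Sigma(sK)\ge2$.

On the other hand, $sK\subseteq b^{-1}B\subseteq[-h,h]^n$. If $P_\s(sK)$
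contains an integer cell, then $\s$ is $b$-shattered by $B$. By Lemma
\ref{hull}, $|\s|\le w$ for an integer $w\le Ch^4d$. Each such projection
contains at most $(2h)^{|\s|}$ cells. Therefore
$$
  \Sigma(sK)\le\sum_{j\le w}(2hn)^j\le n^{2w}.
$$
If $C_1$ is large enough, \eqref{F large} gives
$\log N(K,Q)\ge\log^\e n\cdot\log\Sigma(sK)$.
\end{proof}

\section{The uniform entropy}\label{s:entropy}

Here we prove Theorem \ref{formula}. We need one result on bounded classes.
It is due to Mendelson and Vershynin \cite{MV}, and it is the case $p=10$,
$q=\infty$ of \cite{RV}, Corollary 5.4.

\begin{fact}\label{mv}
Let $G$ be a class of functions bounded by $1$, let $\mu$ be a finitely
supported probability measure, and let $0<t<1/2$. If $A\subseteq G$ is
$t$-separated in $L_{10}(\mu)$, then $\log|A|\le C\,v(G,ct)\log(1/t)$.
\end{fact}

\paragraph{The upper bound}
We may assume that $F$ is finite, and by scaling that $t=32$. Fix $\mu$, and put
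$$
  \theta_k=2^{2^k},\qquad\eta_k=2^{11}\theta_k^{-10}\qquad(k\ge0).
$$
Call a subclass $G\subseteq F$ {\em $k$-small} if
$\mu\{|f-g|>\theta_{j+1}\}\le\eta_j$ for all $f,g\in G$ and all $j\ge k$.

\begin{lemma}\label{refine}
Every $(k+1)$-small class $G\subseteq F$ can be partitioned into at most
$\exp(C2^kv(F,c\theta_k))$ classes that are $k$-small.
\end{lemma}

\begin{proof}
Fix $g_0\in G$. For $f\in G$, let $\tilde f$ be $f-g_0$ truncated to the
interval $[-\theta_{k+2},\theta_{k+2}]$. Then $\tilde f=f-g_0$ outside a set
of measure at most $\eta_{k+1}$. Neither translation nor truncation increases
the combinatorial dimension. Since $\theta_{k+2}=\theta_k^4$, we can apply
Fact \ref{mv} to the functions $\theta_k^{-4}\tilde f$ with
$t=\theta_k^{-3}$. A maximal separated set then yields a partition of $G$ into
the stated number of parts, with
$\|\tilde f-\tilde g\|_{L_{10}(\mu)}\le2\theta_k$ within each part.
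For $f,g$ in the same part, Markov's inequality gives
$$
  \mu\{|f-g|>\theta_{k+1}\}\le2\eta_{k+1}+(2/\theta_k)^{10}\le\eta_k .
$$
The conditions for $j>k$ are inherited from $G$.
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
The class $F$ is $k$-small for all large $k$. Starting from such a $k$, apply
Lemma \ref{refine} repeatedly to split $F$ into $0$-small classes. If $f,g$
lie in the same one, then
$$
  \|f-g\|_{L_2(\mu)}^2\le\theta_1^2+\sum_{j\ge0}\theta_{j+2}^2\,\eta_j
  =16+2^{11}\sum_{j\ge0}\theta_j^{-2}<32^2 .
$$
Consequently
$$
  D(F,32)\le C\sum_{k\ge0}2^kv(F,c\theta_k)
  \le C'\int_c^\infty v(F,s)\,\frac{ds}{s}.
$$
The last step holds because the intervals $(c\sqrt{\theta_k},c\theta_k]$ are
disjoint and have measure $2^{k-1}\log2$ with respect to $ds/s$.
\end{proof}

\remark The integral in \eqref{upper} is at most $\sum_{j\ge0}v(F,c2^jt)$.
Taking square roots term by term and integrating in $t$ gives
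\eqref{rv integral}. If $v(F,as)\le\frac12v(F,s)$ for all $s$, the integral is
at most $2\log a\cdot v(F,ct)$. If $F$ is bounded by $1$, the integrand
vanishes for $s>2$, and we recover the bound of \cite{MV}.

\paragraph{The lower bound}
For a convex class, each shattered set gives a cube in a coordinate
projection. To combine cubes of different sizes, we need separated functions
that vanish on the coordinates already used.

\begin{lemma}\label{section}
Let $K\subset\R^n$ be a symmetric compact convex set. Let $\s,\rho$ be sets of
coordinates such that $|\rho|\le|\s|/2$ and $P_\s K\supseteq[-a,a]^\s$.
Then for every $t>0$, $K$ contains at least $(a/192t)^{|\s|/2}$ points that
vanish on $\rho$ and are $t$-separated in the supremum norm on $\s$.
\end{lemma}

\begin{proof}
Put $\e=t/a$. We may assume that $\e<1/192$, since otherwise one point
suffices. Let $\|\cdot\|$ be the norm on $\R^\s$ with unit ball $P_\s K$.
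Then $\|\cdot\|_\infty\ge a\|\cdot\|$. By a volume comparison, $K$ contains at
least $(8\e)^{-|\s|}$ points whose projections to $\R^\s$ are $8\e$-separated
in $\|\cdot\|$. Also, $P_\rho K$ can be covered by at most $(3/\e)^{|\s|/2}$
translates of $\e P_\rho K$. So a set $A$ of at least $(192\e)^{-|\s|/2}$ of
these points projects into a single translate.

Fix $x_0\in A$. For $x\in A$, choose $w_x\in K$ with
$P_\rho(x-x_0)=2\e P_\rho w_x$. The points $\frac14(x-x_0-2\e w_x)$ lie in $K$
and vanish on $\rho$. Their projections to $\R^\s$ are at distance at least
$\frac14(8\e-4\e)=\e$ from each other in $\|\cdot\|$, hence at least $t$ in
the supremum norm.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
Let $t_1=C_1t$, with $C_1$ to be chosen. Consider any $J\ge0$ and any numbers
$a_0,\ldots,a_J\ge t_1$ with $v(F,a_j)\ge3^j$. We claim that
\begin{equation}\label{claim}
  D(F,t)\ge\frac14\sum_{j=0}^J3^j\log(a_j/t_1).
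\end{equation}
This suffices. Indeed, $v(F,s)\le3\sum_j3^j\one_{\{v(F,s)\ge3^j\}}$, so taking
the supremum in \eqref{claim} gives
$\int_{t_1}^\infty v(F,s)\,ds/s\le12D(F,t)$.

Choose $a_j$-shattered sets $\s_j$ of size $3^j$, and restrict all functions
to their union $\s$. Let $F_0\subseteq F$ be the convex hull of the finitely
many functions needed to shatter these sets, and let $K=F_0-F_0$. By
convexity, $P_{\s_j}F_0$ contains a cube of side $a_j$. Hence
$P_{\s_j}K\supseteq[-a_j,a_j]^{\s_j}$.

Put $\beta_j=2^{j-J-1}$ and $\rho_j=\bigcup_{i<j}\s_i$. Then
$|\rho_j|\le3^j/2$. Lemma \ref{section} gives sets $A_j\subseteq K$ that
vanish on $\rho_j$ and are $(t/\beta_j)$-separated on $\s_j$. The sums
$\sum_j\beta_jx_j$ with $x_j\in A_j$ lie in $K$. Two of them differ by at
least $t$ somewhere on $\s_j$, where $j$ is the first index at which their
terms differ. So they form a set $A\subseteq K$ that is $t$-separated in the
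supremum norm, and
$$
  \log|A|\ge\frac12\sum_j3^j\log\frac{\beta_ja_j}{192t}
  \ge\frac12\sum_j3^j\log(a_j/t)-C3^J .
$$

Let $\mu$ be the uniform probability measure on $\s$. We can cover $F$ by at
most $e^{D(F,t)}$ balls of radius $t$ in $L_2(\mu)$, and hence $K$ by at most
$e^{2D(F,t)}$ balls of radius $2t$. The open cubes of side $t$ centered at the
points of $A$ are disjoint, and a ball of radius $3t$ in $L_2(\mu)$ has volume
at most $(Ct)^{|\s|}$. So each ball of the cover contains at most $C^{|\s|}$
points of $A$. Since $|\s|\le3^{J+1}$, we conclude that
$$
  2D(F,t)\ge\frac12\sum_j3^j\log(a_j/t)-C'3^J .
$$
For $C_1$ large enough this implies \eqref{claim}.
\end{proof}

\end{document}
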